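\documentclass[journal]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage[table]{xcolor}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\PAR}{\mathsf{PAR}}
\newcommand{\SC}{\mathsf{SC}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}

\title{Degree Tables and Explicit Tensors \\ of Rank at Least $3.38n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

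\begin{document}

\maketitle

\begin{abstract}
A generic $n\times n\times n$ tensor has rank of order $n^2$, but over infinite fields the lower bounds for explicit tensors have stopped at $3n$. Bl\"aser asked whether $(3+\varepsilon)n$ can be reached, and whether it can be reached by the multiplication tensor of an algebra. We answer both questions affirmatively. We construct a tensor with entries in $\{0,1\}$ whose rank is at least $3.38n$ over every field, for all large $n$. We also prove that the $2^k$-dimensional algebra $\F[\xi_1,\ldots,\xi_k]/(\xi_1^2,\ldots,\xi_k^2)$ has rank at least $3.128\cdot2^k$ for all large $k$. As a consequence, the rank of a three-way tensor can be more than three times its border rank. The proofs adapt a principle that Byrne, D'Oliveira, and Tait used for degree tables in secure distributed matrix multiplication: if the three interference blocks of a table are small, then so is its useful block.
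\end{abstract}

\section{Introduction}
\label{sec:introduction}

We study lower bounds on the rank of explicit tensors. A tensor is a trilinear form $T\colon A\times B\times C\to\F$ on finite-dimensional vector spaces. Its rank $R(T)$ is the least $N$ for which there are linear forms $\alpha_i,\beta_i,\gamma_i$ with
\begin{equation}
\label{eq:decomposition}
T(a,b,c)=\sum_{i=1}^N\alpha_i(a)\,\beta_i(b)\,\gamma_i(c).
\end{equation}
This is the number of products in an optimal bilinear algorithm for $T$. When $A$, $B$, and $C$ have dimension $n$, almost every tensor has rank $\Omega(n^2)$. The difficulty is to prove a good bound for an explicit family, meaning one whose entries can be listed in time polynomial in $n$.

The main tool for this task is the substitution method, which eliminates a variable and discards one product along with it. There are only $3n$ variables, so this count stops at $3n$. Bl\"aser~\cite{BlaserExplicit} posed the problem of finding an explicit family of rank at least $(3+\varepsilon)n$ for a fixed $\varepsilon>0$, and asked the same question for algebras.

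Our approach comes from secure distributed matrix multiplication. Polynomial codes for that problem are described by degree tables~\cite{GASP}. These are addition tables whose rows and columns are each divided into data exponents and masking exponents. The data--data block is useful, and the other three blocks are interference. Byrne, D'Oliveira, and Tait~\cite[Theorem~3]{BDT} proved that a useful block with $KL$ distinct entries, protected by $\tau$ masks on each side, needs at least $(KL\tau^2)^{1/3}$ interference entries. They chain together coincidences in the three interference blocks and cancel the masks, which produces a coincidence in the useful block. Thus, three small blocks force the fourth to be small.

\begin{figure}[!t]
\centering
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{c|c|c}
 & $Y$ & \cellcolor{blue!25} $V$\\
\toprule
$X$ & \cellcolor{red!25} $T(X,Y,w)\neq0$ for $w\neq0$ & $T(X,V,W)=0$\\
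\midrule
\cellcolor{green!25} $U$ & $T(U,Y,W)=0$ & $T(U,V,W)=0$\\
\bottomrule
\end{tabular}
\caption{A table inside a tensor. The data spaces are $X\subseteq A$ and $Y\subseteq B$, and the masking spaces are $U\subseteq A$ and $V\subseteq B$. The space $W\subseteq C$ plays the part of the decoder. It annihilates the three interference blocks, while each of its nonzero elements detects the red block.}
\label{fig:table}
\end{figure}

We plant such a table inside a tensor, as in Fig.~\ref{fig:table}, with $U$, $V$, and $W$ of a common dimension $m$ close to $n$. The substitution method charges $3m$ products to these three spaces. If only a few products remain, then the interference blocks have very little room, and a linear version of the principle above bounds the useful block. For a suitable tensor, this contradicts the requirement that the useful block be detected by all of $W$.

\subsection{Related Work}
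\label{sec:related}

The substitution method goes back to Pan~\cite{Pan}; see~\cite{BCS} for background. Bl\"aser~\cite{BlaserRadical} used it to find explicit algebras of dimension $n$ and rank at least $(3-o(1))n$. Alexeev, Forbes, and Tsimerman~\cite{AFT} constructed $0/1$ tensors of rank $3n-\Theta(\log n)$ over every field. To our knowledge, the leading constant $3$ has not been improved over any infinite field. It is also the constant in Landsberg's bound for matrix multiplication~\cite{Landsberg}. Over $\F_2$, bounds on error-correcting codes give $3.52n$~\cite{BrownDobkin}, by an argument that depends on the field being small.

The algebra $\F[\xi_1,\ldots,\xi_k]/(\xi_1^2,\ldots,\xi_k^2)$ describes subset convolution, and its tensor is the $k$th Kronecker power of the three-party W state. Its rank is at least $2^{k+1}-1$~\cite{YCGD}. Zuiddam~\cite{Zuiddam} raised this to $(3-o(1))2^k$, and so obtained three-way tensors whose ratio of rank to border rank is at least $3-o(1)$.

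Several of our tools are borrowed. The passage from degree tables to coordinatewise products of subspaces appears in~\cite{MakkonenHollanti,FunctionTables}. The cancellation argument of~\cite{BDT} is a relative of the Pl\"unnecke--Ruzsa inequalities~\cite{Ruzsa}. It counts repeated entries, which are not available for subspaces, so we replace the count by Petridis's minimal-ratio argument~\cite{Petridis}, which Lecouvey~\cite{Lecouvey} carried over to subspaces of algebras. Our first construction uses the leading-position argument of Dvir and Shpilka~\cite{DvirShpilka} and Dvir's observation that dimension expansion gives rank bounds close to $2n$~\cite{Dvir}.

\subsection{Main Contributions}
\label{sec:contributions}

Write $\varphi=(1+\sqrt5)/2$. We prove the following.

\begin{itemize}
\item We give a criterion for exceeding the substitution bound. If a tensor contains a table of size $m$ and has rank $3m+g$, then deleting at most $\varphi g$ dimensions from $V$ and $W$ leaves a tensor of rank at most $m+g$.

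\item We construct explicit $n\times n\times n$ tensors with entries in $\{0,1\}$ and rank at least $\frac{9-\sqrt5}{2}\,n-O(n^{3/4})$ over every field. The constant is $3.3819\ldots$.

\item We show that subset convolution on $k$ elements has rank at least $3.128\cdot2^k$ over every field, for large $k$. This gives explicit commutative algebras of rank above $(3+\varepsilon)$ times their dimension, and a ratio of rank to border rank above $3+\varepsilon$.
\end{itemize}

\section{Two Motivating Examples}
\label{sec:examples}

The first example shows why a table should be expensive. The second shows that a table alone is not enough, and indicates what must be added.

\subsection{A Table of Intervals}

Let $N=3m+g$ with $1\le g\le m$, and let $T=\sum a_ib_jc_\ell$, where the sum runs over $i+j+\ell\equiv0\pmod N$. Over $\mathbb C$, the discrete Fourier transform computes $T$ with $N$ products. Let $U$ and $V$ be the coordinate subspaces with indices $0,\ldots,m-1$, let $W$ have indices $1,\ldots,m$, and let $X$ and $Y$ have indices $m,\ldots,m+g-1$. This is a degree table in the usual sense.

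In the three interference blocks, $i+j+\ell$ lies between $1$ and $N-2$, so $T$ vanishes there. In the useful block, a nonzero entry requires $i+j+\ell=N$, and hence $\ell\ge m-g+2$. Therefore, fewer than $g$ of the $m$ coordinates of $W$ detect the useful block. Its size is controlled by the number of products in excess of $3m$.

\subsection{A Table That Splits into Small Pieces}

Let $m=s^2$, let $i$ and $j$ range over $s$ values, and consider
\[
T_0=\sum_{i,j}\bigl(x_iy_jw_{ij}+u_{ij}y_jz_i+u_{ij}v_{ij}c+av_{ij}w_{ij}\bigr).
\]
This tensor has the pattern of Fig.~\ref{fig:table}. However,
\begin{align*}
T_0=\sum_{i,j}\Bigl(&(u_{ij}+x_i)\,y_j\,(w_{ij}+z_i)\\[-2mm]
&+(u_{ij}+a)\,v_{ij}\,(w_{ij}+c)\\
&-u_{ij}\,(y_j+v_{ij})\,w_{ij}\Bigr)\\
-\sum_i{}&x_i\Bigl(\sum_jy_j\Bigr)z_i-a\Bigl(\sum_{i,j}v_{ij}\Bigr)c,
\end{align*}
so $R(T_0)\le3m+s+1$. The algorithm can treat each pair $(i,j)$ separately because $V$ and $W$ interact through a single diagonal matrix. Our criterion says that a table can be cheap only if this interaction is cheap. Replacing the diagonal matrix by $O(s)$ shifts will raise the rank above $3.38m$.

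\section{Main Results}
\label{sec:main-results}

We state the criterion first and then apply it to two families. All proofs are in Section~\ref{sec:proofs}. For subspaces $A'$, $B'$, and $C'$, we write $T(A',B',C')=0$ if $T$ vanishes on $A'\times B'\times C'$. We write $T[B',C']$ for the restriction of $T$ to $A\times B'\times C'$.

\subsection{The Table Criterion}

\begin{definition}
\label{def:table}
A \emph{table of size $m$} in a tensor $T\colon A\times B\times C\to\F$ consists of subspaces $U,X\subseteq A$, $V,Y\subseteq B$, and $W,Z\subseteq C$, with $\dim U=\dim V=\dim W=m\ge1$, that satisfy the following conditions.
\begin{enumerate}
\item[(T1)] $T(U,V,W)$, $T(X,V,W)$, $T(U,Y,W)$, and $T(U,V,Z)$ are all zero.
\item[(T2)] $T(X,Y,w)\ne0$ for every nonzero $w\in W$, and $T(u,Y,Z)\ne0$ for every nonzero $u\in U$.
\item[(T3)] For some $c_\ast\in C$, the form $T(\cdot,\cdot,c_\ast)$ is nondegenerate on $U\times V$. For some $a_\ast\in A$, the form $T(a_\ast,\cdot,\cdot)$ is nondegenerate on $V\times W$.
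\end{enumerate}
\end{definition}

The conditions that do not appear in Fig.~\ref{fig:table} take the place of security in a degree table: they prevent an algorithm from ignoring the masks.

\begin{theorem}
\label{thm:criterion}
Let $\F$ be infinite, let $T$ contain a table of size $m$, and write $R(T)=3m+g$. Then $g\ge0$, and there are subspaces $V'\subseteq V$ and $W'\subseteq W$ such that
\[
(m-\dim V')+(m-\dim W')\le\varphi g
\]
and $R(T[V',W'])\le m+g$.
\end{theorem}

Thus, to exceed $3m$ by a constant factor, it is enough to exceed $m$ by a constant factor for all large restrictions of $T[V,W]$. That is within reach of standard methods. Since rank cannot increase when the field is extended, the resulting lower bounds also hold over finite fields.

\subsection{The \texorpdfstring{$\PAR_s$}{PAR(s)} Construction}

Our first family connects $V$ to $W$ by shifts taken from a parabola. Let $s\ge2$, and let $p$ be the least odd prime with $p\ge s$, so that $p\le2s$. Set $t=\lceil p^{3/2}\rceil$, $I=\{0,\ldots,s-1\}^2$, and
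\[
D=\{(d_1,d_2)\in\mathbb Z^2:|d_1|,|d_2|<s,\ d_2\equiv d_1^2\ (\mathrm{mod}\ p)\}.
\]
Each $d_1$ admits at most two values of $d_2$, so $|D|<4s$.

\begin{definition}
\label{def:par}
The tensor $\PAR_s$ is
\begin{multline*}
\sum_{(i,j)\in I}\bigl(x_iy_jw_{ij}+u_{ij}y_jz_i+u_{ij}v_{ij}c\bigr)\\
+\sum_{d\in D}\ \sum_{e\in I\cap(I-d)}a_dv_ew_{e+d}.
\end{multline*}
The coordinates of $A$ are $u_{ij},x_i,a_d$, those of $B$ are $v_{ij},y_j$, and those of $C$ are $w_{ij},z_i,c$. We let $U,V,W,X,Y,Z$ be the coordinate subspaces named by the corresponding letters.
\end{definition}

\begin{proposition}
\label{prop:par-restrictions}
If $V'\subseteq V$ and $W'\subseteq W$ both have dimension at least $t$, then
\[
R(\PAR_s[V',W'])>\dim V'+\dim W'-2t.
\]
\end{proposition}

Combining this with the criterion gives our main bound.

\begin{theorem}
\label{thm:par}
Over every field,
\[
R(\PAR_s)\ge3s^2+\frac{s^2-2t}{\varphi^2}.
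\]
\end{theorem}

All three dimensions of $\PAR_s$ are at most $s^2+5s$. Given $n$, take the largest $s$ with $s^2+5s\le n$ and pad with zeros. Since $s^2=n-O(n^{1/2})$, $t=O(n^{3/4})$, and $3+\varphi^{-2}=(9-\sqrt5)/2$, we obtain the following.

\begin{corollary}
\label{cor:explicit}
There is a family of $n\times n\times n$ tensors with entries in $\{0,1\}$, computable in time polynomial in $n$, whose rank over every field is at least
\[
\frac{9-\sqrt5}{2}\,n-O(n^{3/4}).
\]
This exceeds $3.38n$ for all large $n$.
\end{corollary}

\subsection{Subset Convolution}

Tables also occur in tensors that were not designed to contain them. Let $\cA_k=\F[\xi_1,\ldots,\xi_k]/(\xi_1^2,\ldots,\xi_k^2)$. For $a,b,c\in\cA_k$, let $\SC_k(a,b,c)$ be the coefficient of $\xi_1\cdots\xi_k$ in $abc$. The form $\SC_k(1,\cdot,\cdot)$ pairs each monomial with its complement and is nondegenerate. Hence $\SC_k$ is the multiplication tensor of $\cA_k$, up to a relabeling of the outputs.

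\begin{proposition}
\label{prop:sc-restrictions}
Let $k\ge3$, and let $V',W'\subseteq\cA_k$ satisfy $\codim V'+\codim W'\le d$. Then
\[
R(\SC_k[V',W'])\ge\tfrac74\cdot2^k-3d.
\]
\end{proposition}

\begin{theorem}
\label{thm:sc}
Over every field, as $k\to\infty$,
\[
R(\SC_k)\ge\left(3+\frac{3}{10+6\sqrt5}-o(1)\right)2^k.
\]
In particular, the rank of $\cA_k$ is at least $3.128\dim\cA_k$ for all large $k$.
\end{theorem}

Over $\mathbb C$, the border rank of a tensor is the least $N$ such that the tensor is a limit of tensors of rank at most $N$. The border rank of $\SC_k$ is $2^k$~\cite{Zuiddam}, which gives the next statement.

\begin{corollary}
\label{cor:gap}
For all large $k$, the rank of $\SC_k$ over $\mathbb C$ is at least $3.128$ times its border rank.
\end{corollary}

Our bounds remain linear in the dimension, and we do not claim that the constants are optimal for either family. Over $\F_2$, the constant $3.52$ of~\cite{BrownDobkin} is still larger than the one in Corollary~\ref{cor:explicit}.

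\section{Proofs of the Main Results}
\label{sec:proofs}

We first prove an inequality for products of subspaces, then deduce Theorem~\ref{thm:criterion}, and finally treat the two families.

For a finite set $\Omega$, we regard $\F^\Omega$ as an algebra under coordinatewise multiplication. For subspaces $\cP$ and $\cQ$, we write $\cP\cQ$ for the span of all products $fh$ with $f\in\cP$ and $h\in\cQ$. Orthogonality refers to the form $\langle f,h\rangle=\sum_if_ih_i$, for which $\langle ff',h\rangle=\langle f,f'h\rangle$. The support of a subspace is the union of the supports of its elements. Over an infinite field, some single element has that support, because a vector space is not a finite union of proper subspaces.

\subsection{A Product Inequality for Subspaces}

The following lemma takes the place of the cancellation argument in~\cite{BDT}. It says that if $\cP$ and $\cQ$ each enlarge $\cW$ only slightly, then $\cP\cQ$ only slightly enlarges most of $\cW$.

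\begin{lemma}
\label{lem:product}
Let $\cP,\cQ,\cW\subseteq\F^\Omega$ be subspaces with $\dim\cW=m\ge1$. Suppose that $1\in\cQ$, that $\dim\cP\cW'\ge\dim\cW'$ for every subspace $\cW'\subseteq\cW$, and that
\[
\dim\cP\cW\le m+g,\qquad\dim\cQ\cW\le m+g.
\]
Then some subspace $\cW'\subseteq\cW$ satisfies
\begin{equation}
\label{eq:product}
(m-\dim\cW')+(\dim\cP\cQ\cW'-\dim\cP\cW')\le\varphi g.
\end{equation}
\end{lemma}

\begin{proof}
We build a chain $0=\cW_0\subsetneq\cdots\subsetneq\cW_r=\cW$. Given $\cW_{i-1}$, choose $\cW_i$ among the subspaces of $\cW$ that properly contain it so as to minimize
\[
\lambda_i=\frac{\dim\cQ\cW_i-\dim\cQ\cW_{i-1}}{\dim\cW_i-\dim\cW_{i-1}}.
\]
Since $1\in\cQ$, we have $\lambda_1\ge1$. The space $\cW_{i+1}$ was a candidate at step $i$, and its ratio there is a weighted average of $\lambda_i$ and $\lambda_{i+1}$. Hence $\lambda_i\le\lambda_{i+1}$. Set $\theta_i=\lambda_i-1$ and
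\begin{align*}
\delta_i&=\dim\cW_i-\dim\cW_{i-1},\\
\pi_i&=\dim\cP\cW_i-\dim\cP\cW_{i-1}.
\end{align*}
The hypotheses give
\begin{equation}
\label{eq:totals}
\sum_i\delta_i=m,\qquad\sum_i\theta_i\delta_i\le g,\qquad\sum_i\pi_i\le m+g.
\end{equation}
We now run Petridis's argument at each step of the chain.

\begin{claim}
\label{claim:petridis}
$\dim\cP\cQ\cW_i-\dim\cP\cQ\cW_{i-1}\le\lambda_i\pi_i$ for every $i$.
\end{claim}

\begin{proof}
Let $f_1,\ldots,f_h$ be a basis of $\cP$. Put $\cL_0=\cP\cW_{i-1}$ and $\cL_j=\cL_{j-1}+f_j\cW_i$, so that $\cL_h=\cP\cW_i$. Let
\[
\cK_j=\{w\in\cW_i:f_jw\in\cL_{j-1}\}.
\]
Then $\dim\cL_j-\dim\cL_{j-1}=\dim\cW_i-\dim\cK_j$. Also $\cW_{i-1}\subseteq\cK_j$, so the minimality of $\lambda_i$ gives
\[
\dim\cQ\cK_j-\dim\cQ\cW_{i-1}\ge\lambda_i(\dim\cK_j-\dim\cW_{i-1}).
\]
Now $\cQ\cL_j=\cQ\cL_{j-1}+f_j\cQ\cW_i$ and $f_j\cQ\cK_j\subseteq\cQ\cL_{j-1}$. Therefore,
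\begin{align*}
\dim\cQ\cL_j-\dim\cQ\cL_{j-1}
&\le\dim\cQ\cW_i-\dim\cQ\cK_j\\
&\le\lambda_i(\dim\cW_i-\dim\cK_j)\\
&=\lambda_i(\dim\cL_j-\dim\cL_{j-1}).
\end{align*}
Summing over $j$ proves the claim.
\end{proof}

By Claim~\ref{claim:petridis}, $\dim\cP\cQ\cW_j-\dim\cP\cW_j\le\sum_{i\le j}\theta_i\pi_i$. Let
\[
b=\max_{0\le j\le r}\ \sum_{i\le j}(\delta_i-\theta_i\pi_i)\ge0,
\]
and take $\cW'=\cW_j$ for a maximizing $j$. The left side of~\eqref{eq:product} is then at most $m-b$, so it remains to show that $m-b\le\varphi g$.

Let $\mu_i=\min\{\sqrt5,1/\theta_i\}$, with $\mu_i=\sqrt5$ if $\theta_i=0$, and let
\[
\nu_i=1-\mu_i\theta_i=\max\{1-\sqrt5\,\theta_i,0\}.
\]
Both sequences are nonnegative and nonincreasing. The partial sums of $\delta_i-\theta_i\pi_i$ are at most $b$. Those of $\delta_i-\pi_i$ are at most $0$, since $\dim\cP\cW_j\ge\dim\cW_j$. Summation by parts gives
\[
\sum_i\mu_i(\delta_i-\theta_i\pi_i)\le\sqrt5\,b,\qquad\sum_i\nu_i(\delta_i-\pi_i)\le0.
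\]
Adding these and using $\mu_i\theta_i+\nu_i=1$, we get
\begin{equation}
\label{eq:abel}
\sum_i(\mu_i+\nu_i)\delta_i\le\sqrt5\,b+\sum_i\pi_i.
\end{equation}
We check that $\mu_i+\nu_i\ge2\varphi-\varphi^2\theta_i$.

\textit{Case 1:} $\theta_i\ge1/\sqrt5$. Then $\mu_i+\nu_i=1/\theta_i$, and the inequality is AM--GM.

\textit{Case 2:} $\theta_i<1/\sqrt5$. Then $\mu_i+\nu_i=2\varphi-\sqrt5\,\theta_i$, and $\sqrt5<\varphi^2$.

Substituting into~\eqref{eq:abel} and applying~\eqref{eq:totals} yields
\[
2\varphi m-\varphi^2g\le\sqrt5\,b+m+g.
\]
Since $2\varphi-1=\sqrt5$ and $1+\varphi^2=\sqrt5\,\varphi$, this says that $m-b\le\varphi g$.
\end{proof}

\subsection{Proof of the Table Criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Fix a decomposition~\eqref{eq:decomposition} with $N=3m+g$ terms, and view $\alpha$, $\beta$, and $\gamma$ as linear maps into $\F^N$. We will use the masks to clear $m$ coordinates and apply Lemma~\ref{lem:product} on the others.

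The matrix of $T(\cdot,\cdot,c_\ast)$ on $U\times V$ factors as
\[
G_U\operatorname{diag}(\gamma(c_\ast))\,G_V^{\top},
\]
where the $m\times N$ matrices $G_U$ and $G_V$ represent $\alpha|_U$ and $\beta|_V$. It is nonsingular by (T3). By the Cauchy--Binet formula, there is a set $J$ of $m$ columns on which both $G_U$ and $G_V$ are nonsingular. Let $\Omega$ be the complement of $J$, so that $|\Omega|=2m+g$.

For each $x\in X$, there is a unique $\hat x\in x+U$ such that $\alpha(\hat x)$ vanishes on $J$. For each $y\in Y$, there is a unique $\hat y\in y+V$ such that $\beta(\hat y)$ vanishes on $J$. Both assignments are linear. By (T1), for all $u\in U$, $v\in V$, $w\in W$, and $z\in Z$,
\begin{align}
T(\hat x,v,w)&=0,&T(u,\hat y,w)&=0,\label{eq:interference}\\
T(\hat x,\hat y,w)&=T(x,y,w),&T(u,\hat y,z)&=T(u,y,z).\label{eq:useful}
\end{align}
Each of the four left sides involves $\hat x$ or $\hat y$, so only the terms of~\eqref{eq:decomposition} indexed by $\Omega$ contribute to it. Define the following subspaces of $\F^\Omega$:
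\begin{gather*}
\cP=\{\alpha(\hat x)|_\Omega:x\in X\},\qquad\cQ_0=\{\beta(\hat y)|_\Omega:y\in Y\},\\
\cU=\alpha(U)|_\Omega,\qquad\cV=\beta(V)|_\Omega,\qquad\cW=\gamma(W)|_\Omega.
\end{gather*}

\begin{claim}
\label{claim:structure}
The following statements hold.
\begin{enumerate}
\item[(a)] $\cP\cW\perp\cV$ and $\cQ_0\cW\perp\cU$.
\item[(b)] $\dim\cP\cQ_0\ge m$.
\item[(c)] The maps $w\mapsto\gamma(w)|_{\supp\cP}$ on $W$ and $u\mapsto\alpha(u)|_{\supp\cQ_0}$ on $U$ are injective.
\item[(d)] Restriction to $\Omega$ is injective on $\beta(V)\gamma(W)$.
\item[(e)] The map $v\mapsto\beta(v)|_\Omega$ on $V$ is injective.
\end{enumerate}
\end{claim}

\begin{proof}
Part (a) restates~\eqref{eq:interference}. By~\eqref{eq:useful} and (T2), if $w\ne0$, then $\gamma(w)|_\Omega$ is not orthogonal to $\cP\cQ_0$. So $W$ embeds in the dual of $\cP\cQ_0$, which proves (b) and the first half of (c). Likewise, if $u\ne0$, then $\alpha(u)\beta(\hat y)\neq0$ for some $y$, which proves the second half.

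By (T1), the space $\beta(V)\gamma(W)\subseteq\F^N$ is orthogonal to $\alpha(U)$. Since $\alpha(U)|_J=\F^J$, it contains no nonzero vector supported on $J$. This is (d). Finally, if $\beta(v)|_\Omega=0$, then (d) gives $\beta(v)\gamma(w)=0$ for all $w\in W$. Hence $T(a_\ast,v,W)=0$, and $v=0$ by (T3).
\end{proof}

By (c) and (e), we may identify $W$ with $\cW$ and $V$ with $\cV$. We now verify the hypotheses of Lemma~\ref{lem:product}. By (a),
\[
\dim\cP\cW\le|\Omega|-m=m+g.
\]
Choose $f\in\cP$ whose support is $\supp\cP$. By (c), multiplication by $f$ is injective on $\cW$. Thus, $\dim\cP\cW'\ge\dim\cW'$ for every $\cW'\subseteq\cW$. In particular, $g\ge0$.

Next, choose $q_0\in\cQ_0$ whose support is $\supp\cQ_0$, and let $e$ be the indicator vector of $\Omega\setminus\supp\cQ_0$. Then $q=q_0+e$ is invertible in $\F^\Omega$. Set
\[
\cQ=q^{-1}(\cQ_0+\F e).
\]
We have $1\in\cQ$, and $\dim\cP\cQ\ge m$ by (b). The space $\cQ_0\cW$ is supported on $\supp\cQ_0$ and is orthogonal to $\cU$, whose restriction to that set has dimension $m$ by (c). Therefore,
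\begin{align*}
\dim\cQ\cW&\le\dim\cQ_0\cW+\dim e\cW\\
&\le(|\supp\cQ_0|-m)+(|\Omega|-|\supp\cQ_0|)\\
&=m+g.
\end{align*}

Let $\cW'$ be the subspace given by Lemma~\ref{lem:product}, and put
\[
\cV'=\cV\cap(\cP\cQ\cW')^\perp.
\]
By (a), all of $\cV$ is orthogonal to the subspace $\cP\cW'$ of $\cP\cQ\cW'$. Hence
\[
m-\dim\cV'\le\dim\cP\cQ\cW'-\dim\cP\cW'.
\]
By~\eqref{eq:product}, the corresponding subspaces $V'\subseteq V$ and $W'\subseteq W$ have total codimension at most $\varphi g$.

It remains to bound the rank. The definition of $\cV'$ implies $\cV'\cW'\perp\cP\cQ$. Together with (d), this gives
\[
\dim\beta(V')\gamma(W')=\dim\cV'\cW'\le|\Omega|-m=m+g.
\]
Because row rank equals column rank, the left side is also the dimension of the span of the $N$ bilinear forms $\beta_i(v)\gamma_i(w)$ on $V'\times W'$. Choose a basis from among these forms, express the others in it, and collect terms in~\eqref{eq:decomposition}. The result is a decomposition of $T[V',W']$ with at most $m+g$ terms.
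\end{proof}

\subsection{The Rank of \texorpdfstring{$\PAR_s$}{PAR(s)}}

We begin with a standard energy estimate for the parabola.

\begin{lemma}
\label{lem:parabola}
If $E,E'\subseteq I$ both have at least $t$ elements, then $e'-e\in D$ for some $e\in E$ and $e'\in E'$.
\end{lemma}

\begin{proof}
View $I$ as a subset of $\F_p^2$, and let $\Pi=\{(x,x^2):x\in\F_p\}$. Since $p$ is odd, each nonzero vector is a difference of two points of $\Pi$ in at most one way. Let $r(z)$ count the representations of $z$ as a sum of a point of $E$ and a point of $\Pi$. Then
\[
\sum_zr(z)=p|E|,\qquad\sum_zr(z)^2\le p|E|+|E|^2.
\]
By Cauchy--Schwarz, $|E+\Pi|\ge p^2|E|/(p+|E|)$. So $E+\Pi$ misses at most $p^3/(p+|E|)<p^{3/2}$ points of $\F_p^2$, and it must meet $E'$. For a pair with $e'\in e+\Pi$, the integer vector $e'-e$ lies in $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:par-restrictions}]
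We first show that
\begin{equation}
\label{eq:disperser}
\PAR_s(A,V'',W'')\ne0
\end{equation}
whenever $V''\subseteq V$ and $W''\subseteq W$ have dimension at least $t$. Order $\mathbb Z^2$ lexicographically. Let $E$ be the set of last nonzero positions of the nonzero vectors in $V''$, and let $E'$ be the set of first nonzero positions of the nonzero vectors in $W''$. Gaussian elimination gives $|E|=\dim V''$ and $|E'|=\dim W''$.

By Lemma~\ref{lem:parabola}, there are $v\in V''$ with last position $e$ and $w\in W''$ with first position $e'$ such that $d=e'-e\in D$. The coefficient of $a_d$ in $\PAR_s(\cdot,v,w)$ is $\sum_fv_fw_{f+d}$. A nonzero term requires $f\le e$ and $f+d\ge e'$, and hence $f=e$. The coefficient is therefore $v_ew_{e'}\ne0$, which proves~\eqref{eq:disperser}.

Now suppose that $\PAR_s[V',W']$ has a decomposition with at most $(\dim V'-t)+(\dim W'-t)$ terms. Divide them into a group of at most $\dim V'-t$ terms and a group of at most $\dim W'-t$ terms. Let $V''\subseteq V'$ be the common kernel of the forms $\beta_i$ in the first group, and let $W''\subseteq W'$ be the common kernel of the forms $\gamma_i$ in the second. Both have dimension at least $t$, and every term vanishes on $A\times V''\times W''$. This contradicts~\eqref{eq:disperser}.
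\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:par}]
By extending the field, we may assume that it is infinite. The subspaces of Definition~\ref{def:par} form a table of size $m=s^2$. Indeed, (T1) holds because $\PAR_s$ has no monomial of type $uvw$, $xvw$, $uyw$, or $uvz$. The monomials $x_iy_jw_{ij}$ and $u_{ij}y_jz_i$ give (T2). The coefficients of $c$ and of $a_{(0,0)}$ give (T3).

Write $R(\PAR_s)=3m+g$, and suppose that $\varphi^2g<m-2t$. The subspaces $V'$ and $W'$ from Theorem~\ref{thm:criterion} have total codimension at most $\varphi g<m-2t$, so each has dimension at least $t$. Proposition~\ref{prop:par-restrictions} gives
\[
m+g\ge R(\PAR_s[V',W'])>2m-\varphi g-2t.
\]
Since $1+\varphi=\varphi^2$, this means that $\varphi^2g>m-2t$, a contradiction.
\end{proof}

\subsection{The Rank of Subset Convolution}

The next proof is the usual substitution argument, arranged so that it tolerates the loss of $d$ dimensions.

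\begin{proof}[Proof of Proposition~\ref{prop:sc-restrictions}]
Fix $d$. For $k\ge0$, let $\rho_k$ be the least rank of $\SC_k[V',W']$ over subspaces of $\cA_k$ with total codimension at most $d$. We show that
\begin{equation}
\label{eq:recursion}
\rho_k\ge2^k-d+\rho_{k-1}\qquad(k\ge1).
\end{equation}
Three applications of~\eqref{eq:recursion} then prove the proposition.

Take $V'$ and $W'$ attaining $\rho_k$. Let $V_1=V'\cap\xi_k\cA_k$ and $W_1=W'\cap\xi_k\cA_k$. Use a bar for images in $\cA_k/\xi_k\cA_k=\cA_{k-1}$. For $a\in\cA_{k-1}$, we have
\begin{equation}
\label{eq:descent}
\SC_k(\xi_ka,v,w)=\SC_{k-1}(a,\bar v,\bar w).
\end{equation}
Let $r_1$ and $r_2$ be the ranks of the form $\SC_k(1,\cdot,\cdot)$ on $V_1\times W'$ and on $V'\times W_1$, respectively. This form induces a perfect pairing between $\xi_k\cA_k$ and $\cA_{k-1}$, so
\begin{align*}
r_1&\ge\dim V_1+\dim\overline{W'}-2^{k-1},\\
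r_2&\ge\dim\overline{V'}+\dim W_1-2^{k-1}.
\end{align*}
Adding gives $r_1+r_2\ge\dim V'+\dim W'-2^k\ge2^k-d$.

In a decomposition of $\SC_k[V',W']$ with $\rho_k$ terms, some $r_1$ of the forms $\beta_i$ are linearly independent on $V_1$. So there is a linear map $\sigma\colon V'\to V_1$ such that these forms vanish at $v-\sigma v$ for every $v\in V'$. The tensor
\[
T'(a,v,w)=\SC_k(a,v-\sigma v,w)
\]
on $\cA_k\times V'\times W'$ has rank at most $\rho_k-r_1$. Since $\xi_k^2=0$, it agrees with $\SC_k$ when $w\in W_1$. The same argument therefore gives a linear map $\sigma'\colon W'\to W_1$ such that
\[
T''(a,v,w)=\SC_k(a,v-\sigma v,w-\sigma'w)
\]
has rank at most $\rho_k-r_1-r_2$.

By~\eqref{eq:descent}, $T''(\xi_ka,v,w)=\SC_{k-1}(a,\bar v,\bar w)$. Thus, $T''$ restricts to $\SC_{k-1}[\overline{V'},\overline{W'}]$. Passing to a quotient does not increase codimension, so $R(T'')\ge\rho_{k-1}$. This proves~\eqref{eq:recursion}.
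\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
We may again assume that the field is infinite, and we take $k\ge20$. Let $U=V=W$ be the span of the monomials whose degree lies in $[0.45k,0.55k]$, and let $X=Y=Z$ be the span of the monomials of degree greater than $0.1k$. By Chebyshev's inequality, $m=\dim U=(1-o(1))2^k$.

These subspaces form a table. Every product of monomials that occurs in (T1) has degree greater than $k$, and so is zero. For (T2), let $w\in W$ be nonzero and choose a monomial that occurs in it. The complementary monomial has degree at least $0.45k$, so it factors as $xy$ with monomials $x\in X$ and $y\in Y$. Then $\SC_k(x,y,w)$ is the coefficient of the chosen monomial in $w$, which is nonzero. The other half of (T2) follows by symmetry. Finally, complementation preserves the degree range $[0.45k,0.55k]$, so (T3) holds with $a_\ast=c_\ast=1$.

Write $R(\SC_k)=3m+g$. The subspaces $V'$ and $W'$ from Theorem~\ref{thm:criterion} have total codimension at most $\varphi g+2(2^k-m)$ in $\cA_k$. By Proposition~\ref{prop:sc-restrictions},
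\[
m+g\ge\tfrac74\cdot2^k-3\varphi g-6(2^k-m).
\]
Hence $(1+3\varphi)g\ge\left(\tfrac34-o(1)\right)2^k$. Since $4(1+3\varphi)=10+6\sqrt5$, we conclude that
\[
R(\SC_k)\ge\left(3+\frac{3}{10+6\sqrt5}-o(1)\right)2^k,
\]
where $3/(10+6\sqrt5)=0.1281\ldots$.
\end{proof}

\end{document}
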